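\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}{Remark}

\begin{document}
\title[Asymptotic stability of multi-kinks]{Asymptotic stability and modified scattering for multi-kinks in 1D scalar field equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of $\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0$ near a multi-kink made of any number of kinks and antikinks with arbitrary distinct velocities. If the vacua have the same mass and the kinks have neither internal modes nor threshold resonances, we prove that the multi-kink is asymptotically stable on the whole line. The radiation decays like $t^{-1/2}$ and scatters with a logarithmic phase correction. No symmetry, integrability or flatness of $W$ is needed, and the result applies to double sine-Gordon and $\phi^8$ models.

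The proof compares the Lorentz boost with a weight adapted to all the kinks at once. The errors are localized at the kinks and are controlled by improved local decay. The quadratic nonlinearity is removed by an explicit local correction to the energy, and the asymptotics are obtained by testing with free wave packets.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of real solutions of
\begin{equation}\label{eq:main}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\qquad x\in\R,
\end{equation}
where $W\ge0$ is smooth. Fix zeros $\omega_0,\dots,\omega_N$ of $W$ (the vacua) such that $\omega_{j-1}\ne\omega_j$ and $W>0$ strictly between $\omega_{j-1}$ and $\omega_j$. We assume that they have the same mass, which we normalize:
\begin{equation}\label{eq:mass}
W''(\omega_0)=\dots=W''(\omega_N)=1.
\end{equation}
Let $K_j$ be a monotone solution of $K_j''=W'(K_j)$ going from $\omega_{j-1}$ at $-\infty$ to $\omega_j$ at $+\infty$. We call it a kink whether it increases or decreases. The linearized operator at $K_j$ is $1+h_j$, where
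\[
h_j=-\partial_x^2+V_j,\qquad V_j=W''(K_j)-1 .
\]
Its ground state is $K_j'$, with eigenvalue $0$. We assume that there is no internal mode and no threshold resonance:
\begin{equation}\label{eq:spec}
(1+h_j)f=\mu f\ \text{ has no nonzero bounded solution for }0<\mu\le1 .
\end{equation}

For rapidities $\theta_1<\dots<\theta_N$ and shifts $b\in\R^N$, put
\[
\Phi_{\theta,b}(t,x)=\omega_0+\sum_{j=1}^N\big(K_j(x\cosh\theta_j-t\sinh\theta_j-b_j)-\omega_{j-1}\big).
\]
A \emph{pure multi-kink} is a solution $\phi_*$ on $t\ge0$ such that, for some such parameters $\theta^*,b^*$ and some $c>0$,
\begin{equation}\label{eq:pure}
\big\|\big(\phi_*-\Phi_{\theta^*,b^*},\,\partial_t(\phi_*-\Phi_{\theta^*,b^*})\big)(t)\big\|_{H^1\times L^2}\lesssim e^{-ct}.
\end{equation}
Chen and Jendrej \cite{CJ1} constructed these solutions for large $t$, for all distinct velocities and all shifts. The choice of $0$ as initial time is only a normalization. Our goal is to show that they are asymptotically stable.

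Two difficulties occur together. The nonlinearity is long range, since it contains quadratic and cubic terms that do not decay in space. In addition, the linearized equation has $N$ potentials moving at different speeds. A wave scattered by one kink reaches the next with undiminished energy, and no single distorted Fourier transform diagonalizes the problem.

We follow an idea that Stewart \cite{St} introduced for the cubic Schr\"odinger equation with one fixed potential. The weight adapted to the potential agrees with the flat vector field up to localized errors, and these are perturbative by improved local decay. All nonlinear estimates can then be made as in the flat case. This idea suits multi-kinks because the flat vector field, here the Lorentz boost, is the same in the rest frame of every kink.

\subsection{Previous work}

Near a vacuum, modified scattering for \eqref{eq:main} is due to Delort \cite{De}; see also Lindblad and Soffer \cite{LS}.

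For a single kink, Kopylova and Komech \cite{KK} proved asymptotic stability when $W$ is quadratic to high order at the vacua. Convergence on bounded intervals was obtained for odd perturbations of the $\phi^4$ kink in \cite{KMM}, and for general perturbations under a repulsivity condition in \cite{KMMV}. Moving kinks with an internal mode were recently treated in the energy space in \cite{CLY}. On the whole line, Germain and Pusateri \cite{GP} proved modified scattering for odd perturbations of double sine-Gordon kinks. The sine-Gordon kink was treated by perturbative methods in \cite{LuS,CL}.

For several kinks, long-time asymptotics are known for the sine-Gordon equation by inverse scattering \cite{CLL}. In non-integrable models, the results we know of concern existence \cite{CJ1}, kink-antikink pairs with zero asymptotic velocity \cite{JKL}, and slow collisions and orbital stability of two $\phi^6$ kinks \cite{Mo}. They do not give decay of the radiation.

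For other non-integrable equations, multi-solitons have been shown to be asymptotically stable in settings where the radiation scatters linearly. For the 1D Schr\"odinger equation, Perelman \cite{Pe} treated two fast solitons and very flat nonlinearities. Chen and Moutinho \cite{CM1} treated $|u|^{2k}u$, $k>11/4$, on a center-stable manifold. They use the linear theory of \cite{CM2}, where relativistic multi-solitons are named as a further direction. See \cite{CJ2} for Klein--Gordon equations in three dimensions. To our knowledge, asymptotic stability on the whole line was not known for any multi-kink with $N\ge2$ in a non-integrable model.

\subsection{Main result}

Inside the light cone we write $t=\tau\cosh y$ and $x=\tau\sinh y$. Throughout, $\delta=1/200$.

\begin{thm}\label{thm:main}
Assume \eqref{eq:mass} and \eqref{eq:spec}, and let $\phi_*$ be a pure multi-kink. For every sufficiently small $\eps>0$ there is $\eta>0$ with the following property. If
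\begin{equation}\label{eq:data}
\big\|\jb{x}^{10}\big(\phi-\phi_*,\,\partial_t\phi-\partial_t\phi_*\big)(0)\big\|_{H^9\times H^8}\le\eta,
\end{equation}
then the solution $\phi$ of \eqref{eq:main} exists for all $t\ge0$, and $|\phi-\phi_*|\le\eps$ for $t\le\eps^{-2}$. There are $\theta^\infty,b^\infty\in\R^N$ and shifts $d(t)\in\R^N$ with
\[
|\theta^\infty-\theta^*|+|b^\infty-b^*|\le\eps,\qquad |d(t)-b^\infty|\lesssim\eps t^{-2\delta},
\]
such that for $t\ge\eps^{-2}$
\begin{equation}\label{eq:decay}
\|\phi(t)-\Phi_{\theta^\infty,d(t)}(t)\|_{L^\infty(\R)}\lesssim\eps t^{-1/2}.
\end{equation}
More precisely, uniformly in $x\in\R$,
\begin{equation}\label{eq:asy}
\phi-\Phi_{\theta^\infty,d(t)}=\frac{\mathbf 1_{|x|\le t-1}}{\tau^{1/2}}\operatorname{Re}\Big(u_\infty(y)\,e^{-i\tau-i\kappa_\infty(y)|u_\infty(y)|^2\log\tau}\Big)+O(\eps t^{-1/2-\delta}).
\end{equation}
The profile $u_\infty$ is continuous, vanishes at each $\theta_j^\infty$, and satisfies $|u_\infty(y)|\lesssim\eps(\cosh y)^{-1/2}$. With $\theta^\infty_0=-\infty$ and $\theta^\infty_{N+1}=\infty$,
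\[
\kappa_\infty(y)=\tfrac1{16}W^{(4)}(\omega_j)-\tfrac5{48}W'''(\omega_j)^2\qquad\text{for }\theta_j^\infty\le y<\theta_{j+1}^\infty .
\]
The implicit constants depend only on $W$ and $\phi_*$.
\end{thm}

\begin{rmk}[Examples]\label{rmk:ex}
By Lemma \ref{lem:ex}, the hypotheses hold in the following cases.
\begin{enumerate}
\item[(i)] The double sine-Gordon potential $W=n+\lambda n^2$, $n=1-\cos\phi$, with any $\lambda>0$ and any chain of adjacent vacua.
\item[(ii)] The $\phi^8$ potential $W=\frac18(n+\lambda n^2)^2$, $n=1-\phi^2$, with $\lambda\ge\frac13$ and vacua alternating between $-1$ and $1$. Here $W'''(\pm1)\neq0$.
\end{enumerate}
\end{rmk}

\begin{rmk}[Cases not covered]
Assumption \eqref{eq:spec} excludes the $\phi^4$ and sine-Gordon models, and \eqref{eq:mass} excludes the $\phi^6$ model. The proof uses both assumptions in an essential way. The norm in \eqref{eq:data} has not been optimized.
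\end{rmk}

\subsection{Sketch of the argument}

As in \cite{Kl1,De,LS}, we evolve in $\tau$. Let $s=\tau y$ be arclength on the hyperboloid, and let $z$ be the radiation. The Lorentz boost is $x\partial_t+t\partial_x=\partial_y=\tau\partial_s$. A bootstrap reduces the theorem to two estimates.

\subsubsection{Slow growth of the weighted norm}

On a hyperboloid each kink is almost at rest. The linearized operator is close to $1+H$, where $H=-\partial_s^2+V$ and $V$ is a sum of distant translates of the $V_j$. The adapted weight is $\tau\sqrt H$, the analogue of the Schr\"odinger weight in \cite{CGV}. We use it only through quadratic forms, so that its comparison with $\tau\partial_s$ is elementary.

The comparison errors have size $\tau\|z\|_{\rm loc}^2$. By \eqref{eq:spec}, the weighted norm controls $\tau\|z\|_{\rm loc}$, which just fails to make these errors integrable. We gain a power of $\tau$ by averaging over time intervals of length $\tau^{1/4}$. On such an interval each kink can be studied alone, so no dispersive estimate for several moving potentials is needed.

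The quadratic term calls for a normal form \cite{Sh}, which we implement as a correction to the energy, as in \cite{HITW}. For most energies this correction is nonlocal. For the energy with weight $3H+4H^2$ it is a differential polynomial. This choice was suggested by the spin five conservation law of the Tzitz\'eica equation \cite{DB}, but it works for every $W$.

\subsubsection{Asymptotic equivalent for the radiation}

After a pointwise normal form, we test the radiation against free wave packets, following Ifrim and Tataru \cite{IT}. Local decay makes the contribution of the kinks integrable in time. What remains is the ODE of the flat problem.

\subsection{Organization of the paper}

Section \ref{sec:pre} contains notation and estimates for one kink. Section \ref{sec:boot} sets up the bootstrap. Sections \ref{sec:weight} and \ref{sec:asy} prove the weighted and pointwise bounds, and Section \ref{sec:proof} completes the proof.

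\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

We write $\jb x=(1+x^2)^{1/2}$, and $c$ denotes small positive constants. For functions on a hyperboloid, a prime means $\partial_s=\tau^{-1}\partial_y$. The norm $\|\cdot\|$, the product $\langle\cdot,\cdot\rangle$ and Sobolev norms refer to $L^2(ds)$. On $W,K_j,V_j$ a prime is the usual derivative. The derivative $\partial_\tau$ is taken at fixed $y$ unless stated otherwise. Equation \eqref{eq:main} becomes
\begin{equation}\label{eq:hyp}
\partial_\tau^2\phi+\tau^{-1}\partial_\tau\phi-\phi''+W'(\phi)=0 .
\end{equation}
Let $D=\partial_\tau+\frac1{2\tau}$. Then $D\partial_s^k=\partial_s^kD-\frac k\tau\partial_s^k$, and
\begin{equation}\label{eq:leib}
\frac d{d\tau}\int F\prod_{i=1}^nf_i\,ds=\sum_i\int F\,Df_i\prod_{l\ne i}f_l\,ds+\int\Big(\partial_\tau F+\frac{2-n}{2\tau}F\Big)\prod_if_i\,ds .
\end{equation}

\subsection{Spectral theory for \texorpdfstring{$h_j$}{hj}}

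The functions $V_j$, $K_j'$ and all their derivatives are $O(e^{-|x|})$. By \eqref{eq:spec}, the only eigenvalue of $h_j$ is $-1$, and there is no resonance at $0$.

We use the following standard facts \cite{DT,Ya}. Let $f_\pm$ be the Jost solutions and $T$ the transmission coefficient. For $\pm k>0$ set $\psi(x,k)=(2\pi)^{-1/2}T(|k|)f_\pm(x,|k|)$. The distorted Fourier transform $f\mapsto\tilde f$ is unitary from $(K_j')^\perp$ onto $L^2$, turns $h_j$ into $k^2$, and is inverted by $f=\int\psi(\cdot,k)\tilde f(k)\,dk$. One has $|f_\pm(x,k)|\lesssim\jb x$ and, in the absence of a resonance, $|T(k)|\lesssim\min(1,|k|)$. Thus
\begin{equation}\label{eq:psi}
|\psi(x,k)|\lesssim\jb x\min(1,|k|).
\end{equation}

To check the examples we use the transformed potential of \cite{KMMV}.

\begin{lemma}\label{lem:ex}
The potentials in Remark \ref{rmk:ex} satisfy \eqref{eq:mass} and \eqref{eq:spec}.
\end{lemma}

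\begin{proof}
Condition \eqref{eq:mass} is immediate. With $\mathcal A=\partial_x-K_j''/K_j'$ we have $1+h_j=\mathcal A^*\mathcal A$ and $\mathcal{AA}^*=-\partial_x^2+U(K_j)$, where $U=(W')^2/W-W''$. In the two cases,
\[
U-1=\frac{\lambda(1+2\lambda)n^2}{1+\lambda n},\qquad U-1=n\big[(2\lambda-\tfrac12)(1+\lambda n)-\lambda^2n^2\big].
\]
The bracket is concave in $n$, and positive at $n=0,1$ if $\lambda\ge\frac13$. So $U(K_j)>1$ in both cases. If $f$ is a real bounded solution in \eqref{eq:spec}, then $g=\mathcal Af$ is bounded and $g''=(U(K_j)-\mu)g$. Hence $g^2$ is convex and bounded, so it is constant, and the equation forces $g=0$. Then $\mu f=\mathcal A^*g=0$.
\end{proof}

\subsection{Dispersive estimates}

Let $\rho_0(x)=e^{-\jb x/10}$. The second bound below is a form of Kato smoothing. It is important that $\|f\|$ appears in neither bound.

\begin{lemma}\label{lem:lin}
If $f\in H^1$, $f\perp K_j'$ and $\ell\ge1$, then
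\begin{align}
\|f'\|^2+\|\rho_0f\|^2&\lesssim\langle h_jf,f\rangle,\label{eq:coer1}\\
\int_0^\ell\|\rho_0e^{\pm it\sqrt{1+h_j}}f\|^2\,dt&\lesssim\ell^{1/2}\langle h_jf,f\rangle .\label{eq:kato}
\end{align}
\end{lemma}

\begin{proof}
We have $\langle h_jf,f\rangle=\|k\tilde f\|^2$. By \eqref{eq:psi} and Cauchy--Schwarz, $|f(x)|\lesssim\jb x\|k\tilde f\|$. Since $\|f'\|^2\le\langle h_jf,f\rangle+C\|\rho_0f\|^2$, this gives \eqref{eq:coer1}.

In the same way, the frequencies $|k|\le\ell^{-1/2}$ contribute $O(\jb x\ell^{-1/4}\|k\tilde f\|)$ pointwise to the flow in \eqref{eq:kato}. For the other frequencies, use $\jb k$ as variable on each half-line and apply Plancherel's theorem in $t$. At fixed $x$, the squared $L^2_t$ norm is at most
\[
C\jb x^2\int_{|k|\ge\ell^{-1/2}}\min(1,k^2)\frac{\jb k}{|k|}|\tilde f|^2\,dk\lesssim\jb x^2\ell^{1/2}\|k\tilde f\|^2 .
\]
Integrating against $\rho_0^2$ gives \eqref{eq:kato}.
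\end{proof}

\section{The bootstrap argument}\label{sec:boot}

Set $\tau_0=1/\eps$. We work in $\tau\ge\tau_0$, so every negative power of $\tau$ is small.

\subsection{Decomposition of the solution}

For parameters $\theta(\tau),b(\tau)$ close to $\theta^*,b^*$, define
\begin{gather*}
\xi_j=\tau\sinh(y-\theta_j)-b_j,\qquad r_j=\tau(y-\theta_j)-b_j,\\
\Phi=\omega_0+\sum_j(K_j(\xi_j)-\omega_{j-1}),\qquad\Psi=\sum_j\sinh(y-\theta_j)K_j'(\xi_j),\\
Y_j=K_j'(r_j),\qquad V=\sum_jV_j(r_j),\qquad H=-\partial_s^2+V,\qquad\rho=\sum_j\rho_0(r_j).
\end{gather*}
For constant parameters, $\Phi=\Phi_{\theta,b}$ and $\Psi=\partial_\tau\Phi$. Note that $r_j=s-s_j$, where the centers $s_j=\tau\theta_j+b_j$ are at least $c\tau$ apart.

We write $\cO(\lambda)$ for a function $F$ with $|\partial_s^kF|\lesssim_k\lambda\rho^5$ for all $k$. Here $\rho^5\simeq\sum_je^{-|r_j|/2}$. We have
\[
|\xi_j+b_j|\ge|r_j+b_j|,\qquad\sinh(y-\theta_j)=\frac{\xi_j+b_j}\tau,\qquad0\le\cosh(y-\theta_j)-1\le\frac{(\xi_j+b_j)^2}{\tau^2}.
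\]
Also $|\partial_s^k(\xi_j-r_j)|\lesssim\tau^{-2}\jb{r_j}^3$ for $|r_j|\le\tau$. Together with the exponential decay and the separation of the kinks, this gives
\begin{equation}\label{eq:approx}
\begin{gathered}
K_j^{(k)}(\xi_j)-K_j^{(k)}(r_j)=\cO(\tau^{-2}),\qquad\Phi'=\cO(1),\qquad\Psi=\cO(\tau^{-1}),\\
W''(\Phi)=1+V+\cO(\tau^{-2}),\qquad(1+H)Y_j=\cO(e^{-c\tau}),\\
W'(\Phi)-\sum_jW'(K_j(\xi_j))=\cO(e^{-c\tau}).
\end{gathered}
\end{equation}

The unknowns are
\[
z=\phi-\Phi,\qquad q=\partial_\tau\phi-\Psi+\frac z{2\tau},\qquad u=\tau^{1/2}(z+iq).
\]
Let $\nu_j=\tau\dot\theta_j+\dot b_j$ and $m=\sum_j(|\nu_j|+|\dot\theta_j|)$. Then
\[
\partial_\tau\xi_j=\sinh(y-\theta_j)-\nu_j-\tau(\cosh(y-\theta_j)-1)\dot\theta_j,\qquad\partial_\tau r_j=\frac{r_j+b_j}\tau-\nu_j .
\]
Each $K_j(\xi_j)$ solves \eqref{eq:hyp} when the parameters are frozen. Therefore
\begin{equation}\label{eq:sys}
Dz=q+f,\qquad Dq=-(1+H)z-\cN-\frac z{4\tau^2}+g,
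\end{equation}
where
\begin{equation}\label{eq:fg}
\begin{aligned}
f&=\Psi-\partial_\tau\Phi=\sum_j\nu_jY_j+\cO(m/\tau),\\
g&=\sum_j\dot\theta_jY_j+\cO(m/\tau+e^{-c\tau})+\cO(\tau^{-2})z,\\
\cN&=W'(\Phi+z)-W'(\Phi)-W''(\Phi)z=\alpha z^2+\beta z^3+O(z^4).
\end{aligned}
\end{equation}
Here $\alpha=\frac12W'''(\Phi)$ and $\beta=\frac16W^{(4)}(\Phi)$. We fix the parameters by requiring
\begin{equation}\label{eq:orth}
\langle z,Y_j\rangle=\langle q,Y_j\rangle=0,\qquad j=1,\dots,N.
\end{equation}
In the variables $(s_j,\theta_j)$ we have $\partial_{s_j}(z,q)=(Y_j,0)+\cO(\tau^{-1})$ and $\partial_{\theta_j}(z,q)=(0,Y_j)+\cO(\tau^{-1})$. So the Jacobian of \eqref{eq:orth} is a fixed invertible diagonal matrix plus $O(\tau^{-1}+\|(z,q)\|_{L^\infty})$. As long as $(z,q)$ is small and the parameters stay close to $\theta^*,b^*$, a solution of \eqref{eq:orth} thus continues as a $C^1$ function of $\tau$.

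Let $\Theta=1+\max_j|\theta_j^*|$ and $w(y)=\cosh\big((|y|-\Theta)_+\big)$. Then $w\simeq\cosh y$, $|\partial_yw|\le w$ and $w\rho\lesssim1$. For $p=0,1$ define
\begin{gather*}
e_2=\tfrac12\big(3(q')^2+4(q'')^2+3(z')^2+7(z'')^2+4(z''')^2\big),\\
A_p^2=\tau^2\Big(\int w^pe_2\,ds+\|\rho z\|^2+\|\rho q\|^2\Big),\qquad B=\|\rho z\|_{H^2}+\|\rho q\|_{H^1}+\tau^{-4}.
\end{gather*}
We will often use the elementary bound
\begin{equation}\label{eq:holder}
|F|\lesssim\jb{r_j}^{1/2}\big(\|F'\|+\|\rho F\|\big),\qquad j=1,\dots,N .
\end{equation}

\subsection{Data on the first hyperboloid}

\begin{lemma}\label{lem:init}
Let $\eps$ be small, and let $\eta$ be small depending on $\eps$. Then $\phi$ exists for $0\le t\le\tau_0^2$, with $|\phi-\phi_*|\le\eps$. It also exists in the region $t\ge\tau_0$, $|x|\ge t-1$, where it is within $\eps t^{-2}$ of $\omega_0$ (for $x<0$) or $\omega_N$ (for $x>0$). At $\tau=\tau_0$ there are parameters satisfying \eqref{eq:orth} for which $w^{1/2}\partial_s^kz\in L^2$ for $k\le3$, $w^{1/2}\partial_s^kq\in L^2$ for $k\le2$, and
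\begin{equation}\label{eq:init}
A_1+\|w^{1/2}u\|_{L^\infty}+|\theta-\theta^*|+|b-b^*|\le\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the pure multi-kink.} Let $\zeta=\phi_*-\Phi_{\theta^*,b^*}$ and $\Box=\partial_t^2-\partial_x^2$. We claim that each derivative of $\zeta$ is $O(e^{-c(t+|x|)})$. We have $(\Box+1)\zeta=F$, where $F$ is the sum of $(1-W''(\Phi_{\theta^*,b^*}))\zeta$, a term quadratic in $\zeta$, and an interaction term which is $O(e^{-c(t+|x|)})$ with all derivatives. By \eqref{eq:pure},
\[
\zeta(t)=\int_t^\infty\jb{i\partial_x}^{-1}\sin\big((t'-t)\jb{i\partial_x}\big)F(t')\,dt' .
\]
This formula gains a derivative. By induction, $(\zeta,\partial_t\zeta)=O(e^{-ct})$ in every $H^k$.

Next, for small $\mu>0$ and $R\ge1$, let
\[
n^2=\int\min(e^{\mu|x|},R)^2(\zeta_t^2+\zeta_x^2+\zeta^2)\,dx .
\]
The energy identity gives $|\dot n|\le(\mu+Ce^{-ct})n+Ce^{-(c-\mu)t}$. Since $n\lesssim Re^{-ct}$, integration from $t=\infty$ gives $n\lesssim e^{-(c-\mu)t}$ uniformly in $R$. Let $R\to\infty$, interpolate with the $H^k$ bounds on unit intervals, and use the equation for time derivatives. This proves the claim.

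By continuous dependence, $\phi$ exists on $[0,\tau_0^2]$ if $\eta$ is small, and there $\phi-\phi_*$ is at most $e^{-\tau_0}$ in the norm of \eqref{eq:data}.

\emph{Step 2: the exterior region.} We use the improved decay outside the cone, as in \cite{Kl2}. Consider $x\ge t-1$; the other side is the same. Now let $\zeta=\phi-\omega_N$ and $\sigma=2+x-t$. Let $\Gamma$ range over $\partial_t,\partial_x,x\partial_t+t\partial_x$, and put
\[
\zeta_k=\sum_{|I|\le k}|\Gamma^I\zeta|,\qquad E(t)=\sum_{|I|\le8}\int_{x\ge t-1}\sigma^4\big(|\partial_{t,x}\Gamma^I\zeta|^2+|\Gamma^I\zeta|^2\big)\,dx .
\]
Step 1 gives $E(\tau_0)\lesssim e^{-c\tau_0}$, and Sobolev's inequality gives $\sigma^2\zeta_8\lesssim E^{1/2}$. While $E$ is small,
\[
|(\Box+1)\Gamma^I\zeta|\lesssim\zeta_{\lfloor k/2\rfloor}\zeta_k,\qquad|I|\le k\le8 .
\]
The identity
\[
(t+x)(\partial_t+\partial_x)=2(x\partial_t+t\partial_x)+(t-x)(\partial_t-\partial_x)
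\]
shows that $|\Box\Gamma^I\zeta|\lesssim\sigma t^{-1}\zeta_{|I|+2}$. Hence $\zeta_k\lesssim\sigma t^{-1}\zeta_{k+2}$ for $k\le6$, and so $\zeta_4\lesssim t^{-2}E^{1/2}$. In the energy identity, the terms from the boundary and from the weight are nonpositive. Thus $\dot E\lesssim t^{-2}E^{3/2}$. It follows that $E\le2E(\tau_0)$ and $\zeta_4\lesssim e^{-c\tau_0}t^{-2}$ for all $t\ge\tau_0$.

\emph{Step 3: the hyperboloid.} If $|x|\le t-1$, then $t\le\tau^2$. So the two regions cover $\{t\ge0,\ t^2-x^2\le\tau_0^2\}$. Recall that $\partial_y=x\partial_t+t\partial_x$ and $\partial_\tau=\cosh y\,\partial_t+\sinh y\,\partial_x$. With the parameters $\theta^*,b^*$, Steps 1 and 2 give
\[
\sum_{k\le3}|\partial_y^kz|+\sum_{k\le2}|\partial_y^kq|\lesssim\frac{e^{-c\tau_0}}{\cosh y}\qquad\text{at }\tau=\tau_0 .
\]
By the inverse function theorem, \eqref{eq:orth} is achieved by changing the parameters by $O(e^{-c\tau_0})$. This changes $z$ and $q$ by $\cO(e^{-c\tau_0})$, and \eqref{eq:init} follows.
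\end{proof}

\subsection{The bootstrap hypotheses}

The semilinear wave equation \eqref{eq:hyp} is locally well posed in the weighted $H^3\times H^2$ class of Lemma \ref{lem:init}, and the solution continues as long as it is bounded. The energy identities below are justified in this class by regularization. We assume that on $[\tau_0,\tau_1]$ we have \eqref{eq:orth} and
\begin{equation}\label{eq:boot}
A_0\le\eps\tau^\delta,\qquad|\theta-\theta^*|+|b-b^*|\le\eps,\qquad\|w^{1/2}u\|_{L^\infty}\le\eps .
\end{equation}
These hypotheses are in force in Sections \ref{sec:weight} and \ref{sec:asy}, where we improve each of them by a factor of $2$. Constants do not depend on $\eps$ or $\tau_1$. With $a=\eps\tau^{\delta-1}$, we have
\begin{equation}\label{eq:cons}
\begin{gathered}
B+\|\rho z\|_{H^3}+\|\rho q\|_{H^2}\lesssim a,\qquad|z|+|q|\lesssim\jb{r_j}^{1/2}a,\\
S:=\|z\|_{W^{2,\infty}}+\|q\|_{W^{1,\infty}}\lesssim\eps\tau^{-1/2}.
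\end{gathered}
\end{equation}

Differentiate \eqref{eq:orth}, using \eqref{eq:approx}--\eqref{eq:fg} and $DY_j=\cO(\tau^{-1}+m)$. This gives
\[
m\lesssim m/\tau+(\tau^{-1}+m)B+B^2+e^{-c\tau}.
\]
Absorbing the terms with $m$, we obtain the modulation estimate
\begin{equation}\label{eq:mod}
m\lesssim\tau^{\delta-1}B .
\end{equation}
In particular $\partial_\tau V$, $\partial_\tau\alpha$ and $\partial_\tau\beta$ are $\cO(\tau^{-1})$.

\section{Weighted estimates}\label{sec:weight}

\subsection{Statement of results}

The aim of this section is the following.

\begin{prop}\label{prop:weight}
On $[\tau_0,\tau_1]$ we have
\[
A_0\le\tfrac12\eps\tau^\delta,\qquad A_1\lesssim\eps\tau^{1/8},\qquad|\theta-\theta^*|+|b-b^*|\le\tfrac12\eps .
\]
Moreover, for $\tau_0\le T\le\tau\le\tau_1$,
\begin{equation}\label{eq:par}
T|\theta(\tau)-\theta(T)|+|b(\tau)-b(T)|\lesssim\eps T^{-2\delta}.
\end{equation}
\end{prop}

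The adapted energy is the quadratic form
\[
E_V=\tfrac12\langle(3H+4H^2)q,q\rangle+\tfrac12\langle(3H+4H^2)(1+H)z,z\rangle .
\]
For $V=0$ it equals $\int e_2\,ds$. Our first result compares the two.

\begin{thm}\label{thm:comp}
We have $E_V=\int e_2\,ds+E_{\rm loc}$, where $E_{\rm loc}$ is a finite sum of terms
\[
\int F\,\partial_s^kz\,\partial_s^lz\,ds\quad(k,l\le2),\qquad\int F\,\partial_s^kq\,\partial_s^lq\,ds\quad(k,l\le1),
\]
with $F=\cO(1)$ and $\partial_\tau F=\cO(\tau^{-1})$. Moreover $\tau^2E_V\simeq A_0^2$.
\end{thm}

The second result says that, on average in time, $B$ is smaller than its bound in \eqref{eq:cons}.

\begin{thm}\label{thm:loc}
For $\tau_0\le T\le\tau_1$, we have $\int_T^{\tau_1}\tau^\delta B\,d\tau\lesssim\eps T^{-2\delta}$.
\end{thm}

For the third, define the cubic density and the corrected energies
\begin{gather*}
e_3=2z(z')^2-2z(q')^2+2qz'q'+2z(z'')^2+10z''(q')^2+\tfrac{10}3(z'')^3,\\
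\cE_p=\tau^2\Big(\int w^p(e_2+\alpha e_3)\,ds+E_{\rm loc}\Big).
\end{gather*}

\begin{thm}\label{thm:energy}
For $p=0,1$,
\[
\frac{d\cE_p}{d\tau}\le\Big(\frac{3p}{14}+C\eps\Big)\frac{A_p^2}\tau+C\eps\tau^{2\delta}B .
\]
\end{thm}

\subsection{Slow growth of the weighted norm}

We first deduce the proposition from these three results.

\begin{proof}[Proof of Proposition \ref{prop:weight}]
Each monomial in $e_3$ has at least two differentiated factors, so $|e_3|\lesssim Se_2$. With Theorem \ref{thm:comp} this gives
\[
\cE_p\simeq A_p^2,\qquad A_1^2\le(1+C\eps)\cE_1+CA_0^2 .
\]
Integrate Theorem \ref{thm:energy} with $p=0$. By \eqref{eq:init}, \eqref{eq:boot} and Theorem \ref{thm:loc},
\[
A_0^2\lesssim\eps^4+\eps^3\tau^{2\delta}+\eps^2\tau_0^{-2\delta}\tau^\delta\lesssim\eps^{2+2\delta}\tau^{2\delta}.
\]
This proves the first bound. For $p=1$, since $\frac3{14}<\frac14$, we get
\[
\dot\cE_1\le\frac{\cE_1}{4\tau}+C\eps^2\tau^{2\delta-1}+C\eps\tau^{2\delta}B,
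\]
and hence $\cE_1\lesssim\eps^2\tau^{1/4}$. Finally, \eqref{eq:mod} gives $\tau|\dot\theta|+|\dot b|\lesssim\tau^\delta B$. Theorem \ref{thm:loc} yields \eqref{eq:par}, which with \eqref{eq:init} improves the bound on the parameters.
\end{proof}

\subsection{Comparison of the adapted and flat energies}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
The operator $H^n-(-\partial_s^2)^n$ has order $2n-2$. Its coefficients are polynomials in $V$ and its derivatives, with no constant term. Integration by parts gives the stated form of $E_{\rm loc}$, and so $\tau^2E_V\lesssim A_0^2$.

For the lower bound, let $\|F\|_*^2=\|F'\|^2+\|\rho F\|^2$. We claim that for $F\in H^1$
\begin{equation}\label{eq:coer}
c\|F\|_*^2\le\langle HF,F\rangle+C\sum_j\langle F,Y_j\rangle^2 .
\end{equation}
Cut the line at the midpoints between consecutive centers $s_j$. Let $F_j$ equal $F$ on the $j$th interval, and extend it continuously by constants. Splitting off the component along $Y_j$, we obtain from \eqref{eq:coer1}
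\[
c\big(\|F_j'\|^2+\|\rho_0(r_j)F_j\|^2\big)\le\|F_j'\|^2+\int V_j(r_j)F_j^2\,ds+C\langle F_j,Y_j\rangle^2 .
\]
Although $F_j$ need not be in $L^2$, it is bounded, so this follows by cutting off at a scale $R\to\infty$. By \eqref{eq:holder}, replacing $F_j$ by $F$ in the three localized terms costs $O(e^{-c\tau})\|F\|_*^2$. Since $\sum_j\|F_j'\|^2=\|F'\|^2$, summing over $j$ proves \eqref{eq:coer}.

Now write
\[
2E_V=3\langle Hq,q\rangle+4\|Hq\|^2+3\langle Hz,z\rangle+7\|Hz\|^2+4\langle H(Hz),Hz\rangle .
\]
By \eqref{eq:orth} and \eqref{eq:approx}, $\langle Hz,Y_j\rangle=O(e^{-c\tau})\|\rho z\|$. Applying \eqref{eq:coer} to $q$, $z$ and $Hz$ gives
\[
E_V\gtrsim\|q\|_*^2+\|z\|_*^2+\|Hq\|^2+\|Hz\|_{H^1}^2 .
\]
As $\partial_s^2=V-H$, the right side controls $\tau^{-2}A_0^2$.
\end{proof}

\subsection{Improved local decay}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Fix $j$ and $T$, and put
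\[
\ell=T^{1/4},\qquad R=T^{1/3},\qquad I=[T,T+\ell]\cap[\tau_0,\tau_1].
\]
On $I$ we have $a\simeq\eps T^{\delta-1}$. Use $r=r_j$ as the space variable, so that
\[
D=\partial_\tau|_r+\Big(\frac{r+b_j}\tau-\nu_j\Big)\partial_r+\frac1{2\tau}.
\]
Let $\chi_0\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and set $(Z,Q)=\chi_0(r/R)(z,q)$. By \eqref{eq:cons}, on $|r|\le2R$ the functions $z,q$ are $O(R^{1/2}a)$ in $L^\infty$ and $O(Ra)$ in $L^2$. In particular,
\begin{equation}\label{eq:cut}
\|Z'\|_{H^1}+\|Q'\|+\|\rho_0Z\|+\|\rho_0Q\|\lesssim a .
\end{equation}
By \eqref{eq:sys},
\[
\partial_\tau|_rZ=Q+F_1,\qquad\partial_\tau|_rQ=-(1+h_j)Z+F_2 .
\]
The contributions to $\|F_1\|_{H^1}+\|F_2\|$ are as follows.
\begin{itemize}
\item The lower order terms in $D$, and $z/(4\tau^2)$, give $O(aR/T)$.
\item The commutator of $\partial_r^2$ with the cutoff gives $O(a/R)$.
\item The nonlinearity $\cN$ gives $O(R^{3/2}a^2)$.
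\item The terms $f,g$ and the other potentials give $O(aT^{\delta-1})$, by \eqref{eq:mod}.
\end{itemize}
The total is $O(aT^{-1/3})$.

Let $P$ be the orthogonal projection onto $(K_j')^\perp$. By \eqref{eq:orth} and \eqref{eq:cons},
\[
\|\rho_0(z-PZ)\|+\|\rho_0(q-PQ)\|\lesssim ae^{-cR}.
\]
We apply Duhamel's formula to $(PZ,PQ)$ from time $T$. The linear flow is bounded on $H^1\times L^2$ on the range of $P$, so the Duhamel term is $O(\ell aT^{-1/3})$. By \eqref{eq:cut},
\[
\langle h_j(1+h_j)PZ,PZ\rangle+\langle h_jPQ,PQ\rangle\lesssim a^2 .
\]
So \eqref{eq:kato} applies to both components of the homogeneous solution. Let $B_0=\|\rho z\|+\|\rho q\|$. Summing over $j$, we obtain
\[
\int_IB_0\,d\tau\lesssim\ell^{3/4}a+\ell^2aT^{-1/3}\lesssim\ell aT^{-1/16}.
\]
Interpolation with \eqref{eq:cons} gives $B\lesssim B_0^{1/3}a^{2/3}+\tau^{-4}$. By H\"older's inequality, $\int_IB\,d\tau\lesssim\ell aT^{-1/48}$. Summing over consecutive intervals gives
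\[
\int_T^{\tau_1}\tau^\delta B\,d\tau\lesssim\eps T^{2\delta-1/48}.
\]
This suffices, because $4\delta<1/48$.
\end{proof}

\subsection{The energy identity}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Call a term \emph{admissible} if it is $O(\eps\tau^{-1}A_p^2+\eps\tau^{2\delta}B)$. By \eqref{eq:cons} and $\tau\ge1/\eps$, the following are admissible:
\[
S^2A_p^2,\quad\tau^{-1}SA_p^2,\quad\tau^{-2}A_p^2,\quad\tau B^2,\quad\tau^2a^2B,\quad\tau^{1+\delta}aB .
\]
Let $f_1,f_2,f_3\in\{z,z',z'',q,q'\}$, where $f_3$ may also be $z'''$ or $q''$. Since $w\rho\lesssim1$,
\begin{equation}\label{eq:loccubic}
\tau^2\int w^p\rho^5|f_1f_2f_3|\,ds\lesssim\tau^2\|\rho f_1\|\,\|\rho f_2\|_{L^\infty}\|\rho f_3\|\lesssim\tau^2a^2B .
\end{equation}
Thus localized cubic terms are admissible.

For an expression $G$ in $(z,q)$, let $dG[F_1,F_2]$ be its variation in the direction $(F_1,F_2)$, with $\tau$ and the coefficients fixed. Direct differentiation gives the two flat identities
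\begin{align}
de_2[q,z''-z]&=(3z''q'+4z'''q'')',\label{eq:id2}\\
de_3[q,z''-z]&=3q'(z^2)'+4q''(z^2)''+J',\label{eq:id3}
\end{align}
where
\[
J=2qz'z''-4zq'z''-8(z')^2q'+\tfrac{10}3(q')^3+10(z'')^2q',\qquad|J|\lesssim Se_2 .
\]

By \eqref{eq:leib} and the commutation rule for $D$,
\begin{equation}\label{eq:dE}
\dot\cE_p=d\cE_p[Dz,Dq]-\tau\int w^p\big(4(q'')^2+7(z'')^2+8(z''')^2\big)\,ds+O(\tau B^2+\tau^{-1}SA_p^2).
\end{equation}
Indeed, the square of a $k$th derivative in $\tau^2e_2$ acquires the factor $(2-2k)/\tau$. The two errors come from $E_{\rm loc}$ and from $\alpha e_3$. We now insert the terms of \eqref{eq:sys} one at a time.

\emph{The linear term $(q,-(1+H)z)$.} The quadratic part of $\tau^{-2}\cE_p$ is $E_V+\int(w^p-1)e_2\,ds$. The variation of $E_V$ vanishes, since $H$ is symmetric. On the support of $w-1$ we have $V=\cO(e^{-c\tau})$, so \eqref{eq:id2} applies there up to an admissible error.

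For the cubic part we use \eqref{eq:id3}. The terms containing $V$ are of the type \eqref{eq:loccubic}. Integrating $J'$ by parts gives a term of that type and a term $O(\tau^{-1}SA_p^2)$. Up to admissible terms, the total is
\begin{equation}\label{eq:linpart}
-\tau\int\partial_y(w^p)\,(3z''q'+4z'''q'')\,ds+\tau^2\int w^p\alpha\big(3q'(z^2)'+4q''(z^2)''\big)\,ds .
\end{equation}

\emph{The nonlinear term $(0,-\cN)$.} A derivative falling on $\Phi$ produces a factor $\cO(1)$. So for $k=1,2$,
\[
|\partial_s^k\cN-\alpha\partial_s^k(z^2)|\lesssim S^2(|z'|+|z''|)+\rho^5\big(z^2+(z')^2\big).
\]
The contribution of $e_2$ is $-\tau^2\int w^p(3q'\cN'+4q''\cN'')\,ds$. It therefore cancels the second integral in \eqref{eq:linpart}, up to admissible terms. The contribution of $E_{\rm loc}$ is of the type \eqref{eq:loccubic}. For $e_3$ we have
\[
|de_3[0,\cN]|\lesssim|\cN||z'q'|+S|\cN'|\,e_2^{1/2}\lesssim S^2e_2+\rho^5z^2e_2^{1/2},
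\]
which is again admissible.

\emph{The remaining terms.} The term $(0,-z/(4\tau^2))$ contributes $O(\tau^{-2}A_p^2)$. By \eqref{eq:fg} and \eqref{eq:mod}, the term $(f,g)$ contributes at most
\[
C\tau^2a\,(m+e^{-c\tau}+\tau^{-2}B)\lesssim\tau^{1+\delta}aB .
\]

It remains to combine the first integral in \eqref{eq:linpart}, which vanishes for $p=0$, with the negative term in \eqref{eq:dE}. We use $|\partial_yw|\le w$ and
\[
4|z'''q''|\le4(q'')^2+8(z''')^2,\qquad3|z''q'|\le7(z'')^2+\tfrac9{28}(q')^2 .
\]
Since $\frac9{28}(q')^2\le\frac3{14}e_2$, the theorem follows.
\end{proof}

\section{Leading order asymptotics}\label{sec:asy}

\subsection{Reduction to wave packet dynamics}

Let $X=\operatorname{Re}u$. By \eqref{eq:sys} and \eqref{eq:mod},
\[
(\partial_\tau+i)u=-i\tau^{-1/2}\alpha X^2-i\tau^{-1}\beta X^3+i\tau^{1/2}z''+O(\mathcal R),
\]
where $\mathcal R=\tau^{-3/2}|u|+\tau^{1/2}\rho^4B$. We apply the classical normal form for an anharmonic oscillator at each point. If $\partial_\tau u=-iu$, then $\partial_\tau+i$ multiplies $u^k\bar u^l$ by $i(1-k+l)$. Accordingly we set
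\[
v=u+\tau^{-1/2}\alpha\big(-\tfrac14u^2+\tfrac12|u|^2+\tfrac1{12}\bar u^2\big)+\tau^{-1}\big(c_1u^3+c_2u\bar u^2+c_3\bar u^3\big).
\]
The quadratic correction removes the term $\alpha X^2$, and changes the cubic term to
\[
-i\tau^{-1}\big(\beta X^3+\alpha^2X^2(\tfrac13\bar u-u)\big).
\]
We choose $c_1,c_2,c_3$, linear in $\beta$ and $\alpha^2$, to remove all its monomials except $|u|^2u$. The coefficient of that monomial inside the parentheses is
\[
\kappa=\tfrac38\beta-\tfrac5{12}\alpha^2=\tfrac1{16}W^{(4)}(\Phi)-\tfrac5{48}W'''(\Phi)^2 .
\]
Since $\partial_\tau\alpha$ and $\partial_\tau\beta$ are $O(\tau^{-1})$, we obtain
\begin{equation}\label{eq:v}
(\partial_\tau+i)v=-i\tau^{-1}\kappa|v|^2v+\tau^{1/2}Mz''+O(\mathcal R).
\end{equation}
Here $M=\partial v/\partial(\operatorname{Im}u)$ is a polynomial in $z,q,\alpha,\beta$ which equals $i$ when $z=q=0$. We have $|M|\lesssim1$, $|v-u|\lesssim\eps\tau^{-1/2}|u|$, and
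\[
|M'|+\tau^{-1/2}|v'|\lesssim|z'|+|q'|+\rho^5(|z|+|q|).
\]
So the bound for $A_1$ in Proposition \ref{prop:weight} gives
\begin{equation}\label{eq:der}
\|w^{1/2}z'\|+\|M'\|+\tau^{-1/2}\|w^{1/2}v'\|\lesssim\eps\tau^{-7/8}.
\end{equation}

Fix a real $\chi\in C_c^\infty(-1,1)$ with integral $1$, and define the profile
\[
\gamma(\tau,y)=e^{i\tau}\int v(\tau,y+\tau^{-1/2}\sigma)\chi(\sigma)\,d\sigma .
\]
This tests $v$ against a free wave packet of width $\tau^{1/2}$ and velocity $\tanh y$.

\begin{lemma}\label{lem:packet}
Let $\bar\kappa=\int\kappa(\tau,y+\tau^{-1/2}\sigma)\chi(\sigma)\,d\sigma$. For all $y\in\R$,
\begin{align}
|u-e^{-i\tau}\gamma|&\lesssim\eps w^{-1/2}\tau^{-1/8},\label{eq:ug}\\
\big|\partial_\tau\gamma+i\tau^{-1}\bar\kappa|\gamma|^2\gamma\big|&\lesssim w^{-1/2}(\eps\tau^{-9/8}+B).\label{eq:ode}
\end{align}
\end{lemma}

\begin{proof}
On the packet, $\partial_\sigma=\tau^{1/2}\partial_s$ and $w\simeq w(y)$. By Cauchy--Schwarz,
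\[
\int_{-1}^1|F|\,d\sigma\lesssim\tau^{-1/4}w(y)^{-1/2}\|w^{1/2}F\| .
\]
So \eqref{eq:der} gives
\begin{equation}\label{eq:osc}
\int_{-1}^1|\partial_\sigma v|\,d\sigma\lesssim\eps w^{-1/2}\tau^{-1/8},
\end{equation}
which proves \eqref{eq:ug}. Next,
\[
e^{-i\tau}\partial_\tau\gamma=\int\Big((\partial_\tau+i)v-\frac\sigma{2\tau}\partial_\sigma v\Big)\chi\,d\sigma .
\]
The last term is acceptable by \eqref{eq:osc}. In the first we insert \eqref{eq:v}. By \eqref{eq:osc} again, $v$ may be replaced by $e^{-i\tau}\gamma$ in the cubic term. An integration by parts gives
\[
\tau^{1/2}\Big|\int Mz''\chi\,d\sigma\Big|\lesssim\int_{-1}^1|z'|\,d\sigma+w^{-1/2}\|M'\|\,\|w^{1/2}z'\|\lesssim\eps w^{-1/2}\tau^{-9/8}.
\]
Finally, since $\tau^{1/2}d\sigma=ds$ and $w\rho\lesssim1$, we have $\int_{-1}^1\mathcal R\,d\sigma\lesssim w^{-1/2}(\eps\tau^{-3/2}+B)$.
\end{proof}

\subsection{Asymptotics for \texorpdfstring{$\gamma$}{gamma}}

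If \eqref{eq:boot} holds for all $\tau\ge\tau_0$, then by \eqref{eq:par} the parameters have limits $\theta^\infty,b^\infty$, and
\begin{equation}\label{eq:lim}
\tau|\theta-\theta^\infty|+|b-b^\infty|\lesssim\eps\tau^{-2\delta}.
\end{equation}

\begin{prop}\label{prop:asy}
On $[\tau_0,\tau_1]$ we have $\|w^{1/2}u\|_{L^\infty}\le\frac12\eps$. If $\tau_1=\infty$, there is a function $u_\infty$ as in Theorem \ref{thm:main} such that
\begin{equation}\label{eq:uasy}
\big|u-u_\infty e^{-i\tau-i\kappa_\infty|u_\infty|^2\log\tau}\big|\lesssim\eps w^{-1/2}\tau^{-3\delta}.
\end{equation}
\end{prop}

\begin{proof}
By Theorem \ref{thm:loc}, the integral of the right side of \eqref{eq:ode} over $[T,\tau_1]$ is $O(\eps w^{-1/2}T^{-3\delta})$. Since $\bar\kappa$ is real, this also bounds the variation of $|\gamma|$ on $[T,\tau_1]$. With \eqref{eq:init} and \eqref{eq:ug} we get $w^{1/2}|u|\lesssim\eps^{1+3\delta}$, which proves the first claim.

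Let $\tau_1=\infty$. Then $|\gamma|$ converges uniformly to a continuous function $G(y)$, with error $O(\eps w^{-1/2}\tau^{-3\delta})$. If $|y-\theta_j^\infty|\ge2\tau^{-1/2}$ for all $j$, then $\bar\kappa-\kappa_\infty=O(e^{-c\tau^{1/2}})$ by \eqref{eq:lim}. Otherwise \eqref{eq:cons} gives $|\gamma|\lesssim\eps\tau^{\delta-1/4}$. In both cases \eqref{eq:ode} remains true with $\kappa_\infty$ in place of $\bar\kappa$. The second bound also shows that $G(\theta_j^\infty)=0$.

It follows that $\gamma e^{i\kappa_\infty G^2\log\tau}$ has a derivative bounded by $Cw^{-1/2}(\eps\tau^{-1-3\delta}+B)$. It therefore converges to a limit $u_\infty$, with $|u_\infty|=G$ and error $O(\eps w^{-1/2}\tau^{-3\delta})$. The limit is continuous, because it vanishes at the jumps of $\kappa_\infty$. Now \eqref{eq:uasy} follows from \eqref{eq:ug}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

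\begin{proof}
By Lemma \ref{lem:init}, the hypotheses \eqref{eq:boot} hold near $\tau_0$. Propositions \ref{prop:weight} and \ref{prop:asy} improve them, so by continuity they hold for all $\tau\ge\tau_0$. By finite speed of propagation, the solutions in $\tau\ge\tau_0$ and in the regions of Lemma \ref{lem:init} form a single bounded solution on $t\ge0$. Thus $\phi$ is global.

It remains to return to the variables $(t,x)$. Set
\[
\tilde b_j(\tau)=b_j(\tau)+\tau(\theta_j(\tau)-\theta_j^\infty),\qquad d_j(t)=\tilde b_j(t/\cosh\theta_j^\infty).
\]
The bounds on $\theta^\infty$, $b^\infty$ and $d(t)$ follow from \eqref{eq:boot} and \eqref{eq:lim}.

Let $t\ge\tau_0^2$ and $|x|\le t-1$, so that $\tau\ge t^{1/2}\ge\tau_0$. Put $X_j=\tau\sinh(y-\theta_j^\infty)=x\cosh\theta_j^\infty-t\sinh\theta_j^\infty$. The pairs $(\theta_j,b_j)$ and $(\theta_j^\infty,\tilde b_j)$ define the same $r_j$. Hence \eqref{eq:approx} gives
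\[
K_j(\xi_j)=K_j(X_j-\tilde b_j(\tau))+\cO(\tau^{-2}).
\]
The derivative of $\tilde b_j$ is $\nu_j+\theta_j-\theta_j^\infty=O(\eps/\tau)$. Therefore
\[
|\tilde b_j(\tau)-d_j(t)|\lesssim\eps\Big|\log\frac{\cosh y}{\cosh\theta_j^\infty}\Big|\le\eps|y-\theta_j^\infty|\le\frac{\eps|X_j|}\tau .
\]
Since $K_j'$ decays like $e^{-|x|}$, we conclude that
\[
|\Phi-\Phi_{\theta^\infty,d(t)}|\lesssim\eps\tau^{-1}\rho\lesssim\eps t^{-1}.
\]
Now $\phi-\Phi=\tau^{-1/2}\operatorname{Re}u$ and $\tau w\simeq t$. So \eqref{eq:boot} gives \eqref{eq:decay} in this region, and \eqref{eq:uasy} with $\tau\ge t^{1/2}$ gives \eqref{eq:asy}.

For $|x|\ge t-1$, Lemma \ref{lem:init} shows that $\phi$ is within $\eps t^{-2}$ of a vacuum, while $\Phi_{\theta^\infty,d(t)}$ is within $O(e^{-ct})$ of the same vacuum. Both estimates therefore hold there as well.
\end{proof}

\end{document}
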